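\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Degenerate graphs of large girth and the Brown--Erd\H{o}s--S\'os problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shapira and Tyomkyn showed that the Brown--Erd\H{o}s--S\'os conjecture, up to an absolute additive constant in the number of vertices, would follow from a conjecture of Conlon. The latter asserts that every $K_{t,t}$-free $t$-degenerate bipartite graph has Tur\'an number $O(n^{2-1/t-\delta})$ for some $\delta>0$. Their argument needs it only for graphs of large girth.

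We disprove Conlon's conjecture for every $t\ge2$ and show that no girth assumption can repair it. There are $t$-degenerate bipartite graphs $H$ of arbitrarily large girth and bounded maximum degree with
\[
\ex(n,H)\ge n^{2-1/t+c/t^3},
\]
where $c>0$ is absolute. These graphs consist of two layers of vertices added to an independent set, and one layer cannot suffice.

We also prove the Brown--Erd\H{o}s--S\'os conjecture, with a power saving, for $k=18$ and all $k\ge26$ in triple systems that have small fibres. Hence constructions of the kind that give the lower bound $n^{2-o(1)}$ for $k\le11$ cannot give it for all $k$. The conjecture for general triple systems is not settled here.
\end{abstract}

\section{Introduction}

A triple system has $n$ points and a quadratic number of triples. How few points can be guaranteed to carry $k$ of its triples? Let $f^{(3)}(n;s,k)$ be the largest size of an $n$-vertex $3$-graph in which no $k$ edges lie on at most $s$ vertices. Brown, Erd\H{o}s, and S\'os~\cite{BES} proved that $f^{(3)}(n;k+2,k)=\Theta(n^2)$. Chao, Huang, and Liu~\cite{CHL} recently found the leading coefficient for all odd $k$, and solved the analogous problem at integer exponents in every higher uniformity.

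With one more vertex, even the order of magnitude is in question. The expected answer, for every $k\ge3$, is
\begin{equation}\label{eq:BES}
n^{2-o(1)}\le f^{(3)}(n;k+3,k)=o(n^2).
\end{equation}
The upper bound is the Brown--Erd\H{o}s--S\'os conjecture, and the lower bound was asked for by Erd\H{o}s, Frankl, and R\"odl~\cite{EFR}. Ruzsa and Szemer\'edi~\cite{RS} proved both for $k=3$.

For general $k$, Conlon, Gishboliner, Levanzov, and Shapira~\cite{CGLS} obtained the bound $o(n^2)$ with $k+O(\log k/\log\log k)$ vertices. Janzer, Methuku, Milojevi\'c, and Sudakov~\cite{JMMS} obtained $O(n^{2-\eps})$ with $k+\lfloor\log_2k\rfloor+38$ vertices. The \emph{constant deficiency conjecture} asks for $o(n^2)$ with $k+O(1)$ vertices.

Shapira and Tyomkyn~\cite{ST} reduced the constant deficiency conjecture to a question about graphs. A graph is \emph{$t$-degenerate} if its vertices can be ordered so that each has at most $t$ earlier neighbours. Let $\mathcal H_{k,d}$ be the family of $2$-degenerate graphs with $k$ vertices and $2k-d$ edges. They proved that it is enough to find one $d$ such that, for every large $k$, all large graphs with $\Omega(n^{3/2})$ edges contain some member of $\mathcal H_{k,d}$. This would follow from the case $t=2$ of the next conjecture, which they attribute to Conlon.

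\begin{conj}[Conlon; see~\cite{ST}]\label{conj}
If $H$ is a $t$-degenerate bipartite graph with no $K_{t,t}$, then $\ex(n,H)=O(n^{2-1/t-\delta})$ for some $\delta=\delta(H)>0$.
\end{conj}

Shapira and Tyomkyn also showed that $\mathcal H_{k,d}$ contains bipartite graphs of girth at least $g$ once $d=d(g)$ is large. So it would suffice to prove Conjecture~\ref{conj} for $t=2$ and graphs of girth at least $g$, for any single value of $g$.

The conjecture has support when all degrees on one side of $H$ are at most $t$. Then $\ex(n,H)=O(n^{2-1/t})$ by results of F\"uredi~\cite{Fu} and of Alon, Krivelevich, and Sudakov~\cite{AKS}. If $H$ also has no $K_{t,t}$, Conlon and Lee~\cite{CL} proved a power saving for $t=2$, and Sudakov and Tomon~\cite{SuT} proved $o(n^{2-1/t})$ for all $t$.

In the other direction, a recent preprint of OpenAI~\cite{OAI} gives a $2$-degenerate bipartite graph with Tur\'an number $\Omega(n^{3/2+\eps})$, refuting an older conjecture of Erd\H{o}s~\cite{Er}. That graph has many layers, and every pair of vertices in a layer gets a common neighbour in the next. It therefore contains $4$-cycles, and Conjecture~\ref{conj} does not apply to it.

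We first point out that the literal statement for $t=2$ fails for a classical reason; we do not know whether this has been recorded. Take the incidence graph formed by four points, the six lines joining them, the three diagonal points $P,Q,R$, and two further lines, one through $P,Q$ and one through $P,R$. It is $2$-degenerate and $C_4$-free. It does not embed in the incidence graph of $PG(2,2^a)$, where the diagonal points of a quadrangle are collinear. Its Tur\'an number is thus $\Omega(n^{3/2})$. However, this example has girth six, so it does not affect the large-girth statement that the reduction needs.

Our main result rules out that statement for every degeneracy, by a polynomial margin that does not depend on the girth. Say that a graph is \emph{$t$-layered of depth $\ell$} if its vertex set splits into sets $A_0,\dots,A_\ell$ such that all edges join consecutive sets and, for $i\ge1$, each vertex of $A_i$ has exactly $t$ neighbours in $A_{i-1}$. Such a graph is bipartite and $t$-degenerate.

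\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $t\ge2$ there is $\Delta=\Delta(t)$ such that, for every $g$, some $t$-layered graph $H$ of depth two has girth greater than $g$, has maximum degree at most $\Delta$, and satisfies
\[
\ex(n,H)\ge n^{2-1/t+c/t^3}
\]
for all sufficiently large $n$.
\end{theorem}

Depth two is best possible, because the bound of~\cite{Fu,AKS} covers depth one. The counterexamples occur inside the families used in the reduction.

\begin{cor}\label{cor:family}
There is $c'>0$ such that for every $g$ there is $d$ with the following property. For every sufficiently large $k$, some bipartite $H\in\mathcal H_{k,d}$ of girth greater than $g$ satisfies $\ex(n,H)\ge n^{3/2+c'}$ for all large $n$.
\end{cor}

These results close the route to the constant deficiency conjecture through Conjecture~\ref{conj}. They do not decide~\eqref{eq:BES}. Nor do they decide the weaker hypothesis of Shapira and Tyomkyn, which asks only for \emph{some} member of $\mathcal H_{k,d}$.

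\subsection{An obstruction to near-quadratic constructions}

The lower bound in~\eqref{eq:BES} is known for $3\le k\le11$, by work of Ruzsa and Szemer\'edi~\cite{RS}, Ge and Shangguan~\cite{GS}, and Kong, Shangguan, and Wang~\cite{KSW}. Their triple systems share a feature: if two vertices of an edge are confined to small blocks, then so is the third. Recall that a $3$-graph is \emph{linear} if no two edges share two vertices.

\begin{definition}\label{def:fibred}
Let $G$ be a linear $3$-partite $3$-graph on $n$ vertices with parts $X,Y,Z$. We call $G$ \emph{$\eps$-fibred} if there is $N$ with $n^{1/10}\le N\le n^{1/5}$ for which the following holds. Each of $X$ and $Y$ has a partition into at most $n^{1+\eps}/N$ blocks of size at most $N$, and for any blocks $P\subseteq X$ and $Q\subseteq Y$, the edges meeting both use at most $n^{\eps}N$ vertices of $Z$.
\end{definition}

\begin{theorem}\label{thm:fibred}
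Let $\eps=1/200$, fix $k$, and let $n$ be sufficiently large. Let $G$ be an $\eps$-fibred $3$-graph on $n$ vertices with at least $n^{2-\eps}$ edges.
\begin{enumerate}
\item If $k\in\{18,22,23,24\}$ or $k\ge26$, then $G$ has $k$ edges on at most $k+3$ vertices.
\item If $4\mid k$, then $G$ has $k$ edges on at most $k+4$ vertices.
\end{enumerate}
\end{theorem}

The second part confirms, for these systems and these $k$, the conjecture of Gowers and Long~\cite{GL} that $f^{(3)}(n;k+4,k)=O(n^{2-\eps})$ for some $\eps=\eps(k)>0$. The closest earlier result is the theorem of Nenadov, Sudakov, and Tyomkyn~\cite{NST}, which proves the Brown--Erd\H{o}s--S\'os conjecture for dense subsets of group tables. Theorem~\ref{thm:fibred} needs no algebraic structure inside the blocks. In particular it applies to the twisted construction of~\cite{KSW}, as we check in Section~\ref{sec:fibred}.

\subsection{Proof strategy}

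\paragraph{Degenerate graphs: independent parents have few common neighbours.}
We label $n$ vertices by random vectors in $\{\pm1\}^m$ and join two vertices when their labels are positively correlated. This host graph, a random sample of a Hamming graph, comes from~\cite{OAI}. So does the idea of following a potential from one layer to the next. The new ingredients are sparse layers, a weak-correlation regime that works for all $t$, and a contraction estimate that ends the argument after two layers.

\medskip\noindent\emph{Where the gain comes from.}
The average number of common neighbours of a $t$-set is dominated by sets whose labels are correlated. A $t$-set with independent labels has polynomially fewer. We can therefore take slightly more than $n^{2-1/t}$ edges while typical $t$-sets have no common neighbour.

\medskip\noindent\emph{Why two layers are enough.}
Each layer of $H$ is attached along a sparse pseudorandom family of $t$-sets. An embedding can correlate most of these $t$-sets only by biasing the labels of the whole parent layer. We show that every large vertex set has small bias, that the bias contracts from one layer to the next, and that it must stay above a fixed level for a further layer to exist. After one contraction it is below that level.

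\paragraph{Fibred systems: a dense graph of nearby pairs.}
We use the auxiliary graph on pairs of vertices from~\cite{SS,ST}, but keep only pairs inside a block. The resulting graph is dense enough to contain $K_{3,b}$, and this yields the required configurations.

\medskip\noindent\textbf{Notation.}
Logarithms are natural. For $x\in\{\pm1\}^A$, let $\bar x$ be the average of its entries. For $b\in[-1,1]$, let $S_b$ be a sum of $t$ independent random signs, each of mean $b$. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:layers} builds the layers of $H$. Section~\ref{sec:host} analyses the host graph and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:family}. Section~\ref{sec:fibred} proves Theorem~\ref{thm:fibred}, and Section~\ref{sec:end} poses two questions.

\section{Sparse pseudorandom layers}\label{sec:layers}

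Fix $t\ge2$. Let $\Gamma$ be a family of $t$-subsets of a vertex set $A$. To \emph{add the layer $\Gamma$} is to add, for each $f\in\Gamma$, a new vertex joined to the $t$ vertices of $f$.

\begin{definition}\label{def:uniform}
The family $\Gamma$ is \emph{$\eta$-uniform} if $|\Gamma|\ge|A|/\eta$ and the following holds for every $x\in\{\pm1\}^A$. When $f$ is chosen uniformly from $\Gamma$, the distribution of $\sum_{a\in f}x_a$ is within total variation distance $\eta$ of the distribution of $S_{\bar x}$.
\end{definition}

\begin{lemma}\label{lem:layer}
For every $0<\eta<1/2$ there is $D=D(t,\eta)$ such that the following holds for all $g\ge3$, all $\Delta_0$, and all sufficiently large $L$. Let $B$ be a graph with girth greater than $g$ and maximum degree at most $\Delta_0$, and let $A\subseteq V(B)$ have size $L$. Then there is an $\eta$-uniform family $\Gamma$ on $A$ such that each vertex lies in at most $D$ members, and adding the layer $\Gamma$ keeps the girth greater than $g$.
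\end{lemma}

\begin{proof}
Put $K=\lceil4/\eta^2\rceil$, $M=KL$, and $D=\lceil16t^2K/\eta\rceil$. Choose $f_1,\dots,f_M\in A^t$ independently and uniformly.

Fix $x\in\{\pm1\}^A$ and a set $U$ of possible values of $S_{\bar x}$. The sum of $x$ over the entries of $f_i$ is distributed as $S_{\bar x}$. By Hoeffding's inequality~\cite{Ho}, the proportion of indices $i$ for which this sum lies in $U$ exceeds $\mathbb P(S_{\bar x}\in U)+\eta/2$ with probability at most $e^{-\eta^2M/2}\le e^{-2L}$. There are $2^{L+t+1}$ choices of $(x,U)$. So with probability at least $3/4$, the empirical distribution is within distance $\eta/2$ of that of $S_{\bar x}$ for every $x$.

Now process the tuples in order, starting from $B$. Accept $f_i$ if its entries are pairwise at distance at least $g$ in the current graph and each entry lies in fewer than $D$ accepted tuples. On acceptance, add a new vertex joined to the entries of $f_i$. This creates no cycle of length at most $g$. The accepted tuples give distinct $t$-sets, since $g\ge3$.

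The current graph always has maximum degree at most $\Delta_0+D+t$. Its balls of radius $g$ therefore have at most $R$ vertices, where $R$ does not depend on $L$. At most $tM/D$ vertices lie in $D$ accepted tuples. Given the past, $f_i$ is thus rejected with probability at most
\[
\frac{t^2R}{L}+\frac{t^2M}{DL}\le\frac\eta8 .
\]
By Markov's inequality, with probability at least $3/4$ at most $\eta M/2$ tuples are rejected.

Fix an outcome in which both events occur, and let $\Gamma$ consist of the accepted sets. Then $|\Gamma|\ge M/2\ge L/\eta$. Discarding the rejected tuples moves each empirical distribution by at most $\eta/2$, so $\Gamma$ is $\eta$-uniform.
\end{proof}

\section{The host graph}\label{sec:host}

\subsection{Parameters and two estimates}

For $\lambda>0$ with $t\lambda\le1$, put
\[
\rho=\tanh\lambda,\qquad I=\lambda\rho-\log\cosh\lambda,\qquad
\Lambda=\E\log\cosh(\lambda S_0),
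\]
and
\[
\delta=t\log\cosh\lambda-\Lambda,\qquad \nu=tI+\frac\delta2,\qquad \eta=\frac{\delta}{32}.
\]
For $|u|\le1$ we have $\log\cosh u=u^2/2-u^4/12+O(u^6)$. Also $\E S_0^2=t$, $\E S_0^4=3t^2-2t$, and $\E S_0^6\le15t^3$. Hence, with absolute implied constants,
\[
I=\frac{\lambda^2}2+O(\lambda^4),\qquad
\delta=\frac{t(t-1)}4\lambda^4+O(t^3\lambda^6).
\]
We fix $\lambda^2=\kappa/t^3$, where $\kappa>0$ is a small absolute constant. Then $t\lambda\le1$, $\delta=\Theta(t^2\lambda^4)$, and $\nu=\Theta(t\lambda^2)$. Since $t^4\lambda^4\nu=O(\kappa\delta)$, we may choose $\kappa$ so that
\begin{equation}\label{eq:param}
0<\delta<1\qquad\text{and}\qquad 256\,t^4\lambda^4\nu<\delta .
\end{equation}
Moreover,
\begin{equation}\label{eq:gain}
\frac1t-\frac I\nu=\frac{\delta}{2t\nu}\ge\frac{2c}{t^3}
\end{equation}
for an absolute constant $c>0$.

\begin{fact}\label{fact:bias}
For every $b\in[-1,1]$,
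\[
\E\log\cosh(\lambda S_b)\le\Lambda+\tfrac12t^2\lambda^2b^2
\qquad\text{and}\qquad
|\E\tanh(\lambda S_b)|\le t\lambda|b|.
\]
\end{fact}

\begin{proof}
For a smooth function $\phi$, let $F(b)=\E\phi(S_b)$. Let $S'$ and $S''$ be sums of $t-1$ and $t-2$ independent signs of mean $b$. Then
\[
F'(b)=t\,\E\frac{\phi(S'+1)-\phi(S'-1)}2,\qquad
F''(b)=t(t-1)\,\E\frac{\phi(S''+2)-2\phi(S'')+\phi(S''-2)}4 .
\]
Thus $|F'|\le t\|\phi'\|_\infty$ and $|F''|\le t^2\|\phi''\|_\infty$. If $\phi(u)=\log\cosh(\lambda u)$, then $F$ is even and $\|\phi''\|_\infty\le\lambda^2$. If $\phi(u)=\tanh(\lambda u)$, then $F$ is odd and $\|\phi'\|_\infty\le\lambda$. Both bounds follow from Taylor's theorem.
\end{proof}

\begin{fact}\label{fact:subg}
Let $z_1,\dots,z_M$ be independent random signs with arbitrary means, and let $\mu=\E\bar z$. Then $\E\exp\bigl(M(\bar z-\mu)^2/4\bigr)\le\sqrt2$.
\end{fact}

\begin{proof}
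Put $\xi=\sqrt M(\bar z-\mu)$. Hoeffding's lemma~\cite{Ho} gives $\E e^{u\xi}\le e^{u^2/2}$ for all real $u$. If $\gamma$ is an independent standard Gaussian, then
$\E e^{\xi^2/4}=\E e^{\gamma\xi/\sqrt2}\le\E e^{\gamma^2/4}=\sqrt2$.
\end{proof}

\subsection{Bias in the host graph}

Let $m=\lceil(\log n)/\nu\rceil$, so that $n\le e^{\nu m}$. Choose $w_1,\dots,w_n\in\{\pm1\}^m$ independently and uniformly. The \emph{host graph} $G$ has vertex set $[n]$, and distinct vertices $i,i'$ are adjacent when $\langle w_i,w_{i'}\rangle\ge\rho m$.

\begin{lemma}\label{lem:edges}
With high probability, $e(G)\ge n^{2-1/t+c/t^3}$.
\end{lemma}

\begin{proof}
Since $\rho=\tanh\lambda$, we have $I=\frac{1+\rho}2\log(1+\rho)+\frac{1-\rho}2\log(1-\rho)$. By Stirling's formula, each pair is an edge with probability $q=e^{-Im+o(m)}=n^{-I/\nu+o(1)}$.

Conditioning on $w_i$ does not change the probability that $i$ is adjacent to a given vertex. So the edge indicators are pairwise independent. Chebyshev's inequality gives $e(G)=(1+o(1))q\binom n2$ with high probability, and we conclude by~\eqref{eq:gain}.
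\end{proof}

For a family $x=(x_a)_{a\in A}$ of vectors in $\{\pm1\}^m$, define its \emph{bias} by
\[
\beta(x)=\frac1m\sum_{j=1}^m\Bigl(\frac1{|A|}\sum_{a\in A}x_a(j)\Bigr)^2\ge0 .
\]

\begin{lemma}\label{lem:start}
Fix $L\ge1/\nu$. With high probability, the labels of any $L$ distinct vertices have bias at most $8\nu$.
\end{lemma}

\begin{proof}
For a fixed set of $L$ vertices, Fact~\ref{fact:subg} applied in each coordinate gives $\E e^{Lm\beta/4}\le2^{m/2}$. Hence $\mathbb P(\beta>8\nu)\le2^{m/2}e^{-2\nu Lm}$. There are at most $e^{\nu Lm}$ such sets, so the total failure probability is at most $(\sqrt2/e)^m$.
\end{proof}

The next lemma is the key step. It shows that adding a layer both contracts the bias and subtracts a fixed amount from it.

\begin{lemma}[Contraction]\label{lem:contract}
Fix an $\eta$-uniform family $\Gamma$ on a set $A$. With high probability, the following holds for every family $x=(x_a)_{a\in A}$ in $\{\pm1\}^m$ and every injection $\psi\colon\Gamma\to[n]$. Put $z_f=w_{\psi(f)}$. If $\langle x_a,z_f\rangle\ge\rho m$ whenever $a\in f\in\Gamma$, then
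\begin{equation}\label{eq:contract}
\beta(z)\le8t^2\lambda^2\beta(x)-2\delta .
\end{equation}
\end{lemma}

\begin{proof}
Write $M=|\Gamma|$, and fix $x$ and $\psi$. The vectors $z_f$ are independent and uniform. We bound the mean of
\[
W=\exp\Bigl(\lambda\sum_{f\in\Gamma}\sum_{a\in f}\langle x_a,z_f\rangle+\frac{Mm}8\,\beta(z)\Bigr),
\]
which is a product of $m$ independent factors, one for each coordinate.

Fix a coordinate $j$. Let $b$ be the average of the entries $x_a(j)$, and put $s_f=\sum_{a\in f}x_a(j)$ and $\zeta_f=z_f(j)$. The $j$th factor has mean
\[
\E\exp\Bigl(\lambda\sum_fs_f\zeta_f+\frac{M\bar\zeta^2}8\Bigr)
=\prod_f\cosh(\lambda s_f)\cdot\widetilde\E\exp\Bigl(\frac{M\bar\zeta^2}8\Bigr).
\]
Here $\widetilde\E$ refers to the tilted distribution, in which the signs $\zeta_f$ are independent with means $\tanh(\lambda s_f)$. Let $\mu$ be the average of these means. Since $\bar\zeta^2\le2\mu^2+2(\bar\zeta-\mu)^2$, Fact~\ref{fact:subg} bounds the last expectation by $\sqrt2\,e^{M\mu^2/4}$.

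As $|\lambda s_f|\le1$, the values $\log\cosh(\lambda s_f)$ lie in $[0,1]$. The values $\tanh(\lambda s_f)$ lie in $[-1,1]$. Uniformity of $\Gamma$ and Fact~\ref{fact:bias} now give
\[
\frac1M\sum_f\log\cosh(\lambda s_f)\le\Lambda+\tfrac12t^2\lambda^2b^2+\eta,
\qquad |\mu|\le t\lambda|b|+2\eta .
\]
The second bound implies $\mu^2/4\le\frac12t^2\lambda^2b^2+\eta$, because $\eta\le1/2$. Multiplying over all coordinates,
\begin{equation}\label{eq:moment}
\E W\le2^{m/2}\exp\Bigl(Mm\bigl(\Lambda+t^2\lambda^2\beta(x)+2\eta\bigr)\Bigr).
\end{equation}

Suppose that all the inner product conditions hold but~\eqref{eq:contract} fails. Then
\[
\log W\ge Mm\bigl(t\lambda\rho+t^2\lambda^2\beta(x)-\delta/4\bigr).
\]
Our choice of parameters gives $t\lambda\rho-\Lambda=tI+\delta=\nu+\delta/2$. By~\eqref{eq:moment} and Markov's inequality, this event has probability at most
\[
2^{m/2}\exp\bigl(-Mm(\nu+\delta/4-2\eta)\bigr).
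\]
There are at most $e^{\nu Mm}$ choices of $\psi$ and $2^{|A|m}$ choices of $x$. Since $|A|\le\eta M$, we have $2^{(|A|+1/2)m}\le e^{2\eta Mm}$. The total failure probability is therefore at most
\[
\exp\bigl(-Mm(\delta/4-4\eta)\bigr)=e^{-\delta Mm/8}=o(1).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:family}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $g\ge3$. Start with an independent set $A_0$ of sufficiently large size $L\ge1/\nu$. By Lemma~\ref{lem:layer}, add an $\eta$-uniform layer $\Gamma_1$ on $A_0$, and call the set of new vertices $A_1$. As $|A_1|\ge L$, we can apply the lemma again to add an $\eta$-uniform layer $\Gamma_2$ on $A_1$, with new vertex set $A_2$. The resulting graph $H$ is $t$-layered of depth two and has girth greater than $g$. Its maximum degree is at most $D(t,\eta)+t$, which depends only on $t$.

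For large $n$, fix a host graph $G$ satisfying Lemma~\ref{lem:edges}, Lemma~\ref{lem:start}, and Lemma~\ref{lem:contract} for both $\Gamma_1$ and $\Gamma_2$. Suppose that $G$ contains a copy of $H$. Let $\beta_i$ be the bias of the labels on the image of $A_i$. Then
\[
\beta_0\le8\nu,\qquad \beta_1\le8t^2\lambda^2\beta_0,\qquad \beta_2\le8t^2\lambda^2\beta_1-2\delta .
\]
It follows that $\beta_2\le512\,t^4\lambda^4\nu-2\delta$, which is negative by~\eqref{eq:param}. This is impossible. So $G$ is $H$-free, and Lemma~\ref{lem:edges} gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:family}]
Take the graph $H$ just constructed for $t=2$, with $L$ large, and put $d=2L$. Then $e(H)=2v(H)-d$. We add vertices of degree two one at a time, following the greedy procedure of~\cite{ST}.

Suppose that the current bipartite graph has $k$ vertices, $2k-d$ edges, and maximum degree at most $\max\{\Delta,8\}$. Its larger side has at least $k/2$ vertices, and at most $k/4$ of them have degree at least $8$. Since $k\ge L$ is large, two of the others are at distance at least $g$. Join a new vertex to these two. This preserves bipartiteness, $2$-degeneracy, the girth condition, and the degree bound. Every graph obtained contains $H$, so we may take $c'=c/8$.
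\end{proof}

\section{Proof of Theorem~\ref{thm:fibred}}\label{sec:fibred}

We use the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}: a $K_{3,b}$-free graph on $v$ vertices has $O_b(v^{5/3})$ edges.

\begin{proof}[Proof of Theorem~\ref{thm:fibred}]
Put two edges of $G$ in the same class if they meet the same block of $X$, meet the same block of $Y$, and have the same vertex in $Z$. The number of classes is at most $T=n^{2+3\eps}/N$. Since $e(G)\ge2T$, the Cauchy--Schwarz inequality shows that the number of ordered pairs of distinct edges in a common class is at least
\[
\frac{e(G)^2}{T}-e(G)\ge\frac{e(G)^2}{2T}\ge\frac12Nn^{2-5\eps}.
\]

For each block $P$ of $X$ or $Y$, choose vertices $u_P,u_P'\in P$ uniformly, with all choices independent. Form a bipartite graph $B$ on the blocks by joining $P\subseteq X$ to $Q\subseteq Y$ if, for some $z\in Z$, the triples $u_Pu_Qz$ and $u'_Pu'_Qz$ are distinct edges of $G$.

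Each ordered pair counted above arises in this way with probability at least $N^{-4}$. By linearity, each edge of $B$ comes from only one such pair. So some outcome satisfies
\[
e(B)\ge\tfrac12n^{2-5\eps}N^{-3},\qquad v(B)\le2n^{1+\eps}/N .
\]
As $N\le n^{1/5}$, we obtain
\[
\frac{e(B)}{v(B)^{5/3}}\ge\frac18\,n^{1/3-7\eps}N^{-4/3}\ge\frac18\,n^{1/15-7\eps}\longrightarrow\infty .
\]
Hence $B$ contains $K_{3,b}$ for any fixed $b$, once $n$ is large.

A subgraph of $B$ with $v$ vertices and $h$ edges gives $2h$ distinct edges of $G$ on at most $2v+h$ vertices. For the first part, let $h=\lceil k/2\rceil$ and take $h$ edges of a copy of $K_{3,\lceil h/3\rceil}$. We get at least $k$ edges on at most $6+2\lceil h/3\rceil+h$ vertices.

For $h\ge14$ this is at most $2h+2\le k+3$, which covers all $k\ge27$. For $h=9,11,12,13$ it equals $21,25,26,29$ respectively, which covers $k=18,22,23,24,26$.

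For the second part, a copy of $K_{2,k/4}$ gives $k$ edges on at most $k+4$ vertices.
\end{proof}

We finish by listing three families that are $\eps$-fibred for large $n$.
\begin{enumerate}
\item Systems of triples $(y,y+s,y+as)$, where $a\ge2$ is a fixed integer and the parts are intervals of integers or copies of a cyclic group. Take the blocks to be intervals of length $N$. The third vertex then takes $O_a(N)$ values. The constructions of~\cite{RS,GS} for triple systems have this form.

\item The systems of~\cite{KSW}. Their parts are copies of $\mathbb F_p^\ell$ with $\ell\to\infty$, and their edges satisfy $z_1=x_1+y_1$ and $z_i=x_i+y_i+x_{i-1}y_{i-1}^2$. Define a block by fixing all but the last $\lceil\ell/8\rceil$ coordinates. This fixes the same coordinates of $z$, and $N=n^{1/8+o(1)}$. The same argument applies to any construction on these parts in which $z_i$ depends only on the first $i$ coordinates of $x$ and $y$.

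\item Subsets of the multiplication table of a quasigroup that has a congruence whose classes have size between $n^{1/10}$ and $n^{1/5}$. Take the blocks to be these classes.
\end{enumerate}
Every member of these families with $n^{2-o(1)}$ edges therefore contains $18$ edges on at most $21$ vertices.

\section{Concluding remarks}\label{sec:end}

Theorem~\ref{thm:main} shows that degeneracy and large girth together do not force the exponent $3/2$. A proof of the constant deficiency conjecture along the lines of~\cite{ST} must use more. It could choose special members of $\mathcal H_{k,d}$. It could also use the fact that a graph with no member of $\mathcal H_{k,d}$ has bounded codegrees, which our host graphs do not have. The quadrangle example from the introduction does have a $C_4$-free host, but its girth is six.

\begin{ques}
Is there $g$ such that, for every $2$-degenerate bipartite graph $H$ of girth at least $g$, every $n$-vertex graph containing neither $C_4$ nor $H$ has $o(n^{3/2})$ edges?
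\end{ques}

Theorem~\ref{thm:fibred} shows that any construction for the lower bound in~\eqref{eq:BES} at $k=18$ must avoid small fibres. It is natural to ask whether that lower bound fails for large $k$.

\begin{ques}
Is it true that for every sufficiently large $k$ there is $\eps>0$ with $f^{(3)}(n;k+3,k)=O(n^{2-\eps})$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AKS} N. Alon, M. Krivelevich, and B. Sudakov. Tur\'an numbers of bipartite graphs and related Ramsey-type questions. \emph{Combin. Probab. Comput.} 12 (2003), 477--494.

\bibitem{BES} W. G. Brown, P. Erd\H{o}s, and V. T. S\'os. Some extremal problems on $r$-graphs. In \emph{New Directions in the Theory of Graphs}, Academic Press, 1973, 53--63.

\bibitem{CHL} T.-W. Chao, X. Huang, and H. Liu. Asymptotics of the Brown--Erd\H{o}s--S\'os problem at integer exponents. arXiv:2609.38115, 2026.

\bibitem{CGLS} D. Conlon, L. Gishboliner, Y. Levanzov, and A. Shapira. A new bound for the Brown--Erd\H{o}s--S\'os problem. \emph{J. Combin. Theory Ser. B} 158 (2023), 1--35.

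\bibitem{CL} D. Conlon and J. Lee. On the extremal number of subdivisions. \emph{Int. Math. Res. Not.} (2021), 9122--9145.

\bibitem{Er} P. Erd\H{o}s. Some recent results on extremal problems in graph theory. In \emph{Theory of Graphs (Rome, 1966)}, Gordon and Breach, 1967, 117--123.

\bibitem{EFR} P. Erd\H{o}s, P. Frankl, and V. R\"odl. The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent. \emph{Graphs Combin.} 2 (1986), 113--121.

\bibitem{Fu} Z. F\"uredi. On a Tur\'an type problem of Erd\H{o}s. \emph{Combinatorica} 11 (1991), 75--79.

\bibitem{GS} G. Ge and C. Shangguan. Sparse hypergraphs: new bounds and constructions. \emph{J. Combin. Theory Ser. B} 147 (2021), 96--132.

\bibitem{GL} W. T. Gowers and J. Long. The length of an $s$-increasing sequence of $r$-tuples. \emph{Combin. Probab. Comput.} 30 (2021), 686--721.

\bibitem{Ho} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

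\bibitem{JMMS} O. Janzer, A. Methuku, A. Milojevi\'c, and B. Sudakov. Power saving for the Brown--Erd\H{o}s--S\'os problem. \emph{Discrete Anal.} (2025), Paper No. 5.

\bibitem{KSW} X. Kong, C. Shangguan, and X. Wang. A near-quadratic lower bound for the Brown--Erd\H{o}s--S\'os $(9,6)$-problem. arXiv:2611.05261, 2026.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os, and P. Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{NST} R. Nenadov, B. Sudakov, and M. Tyomkyn. Proof of the Brown--Erd\H{o}s--S\'os conjecture in groups. \emph{Math. Proc. Cambridge Philos. Soc.} 169 (2020), 323--333.

\bibitem{OAI} OpenAI. Counterexamples to the compactness and degeneracy conjectures for extremal numbers. Preprint, 2026.

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, 1978, 939--945.

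\bibitem{ST} A. Shapira and M. Tyomkyn. A new approach for the Brown--Erd\H{o}s--S\'os problem. \emph{Israel J. Math.} 267 (2025), 717--728.

\bibitem{SS} D. Solymosi and J. Solymosi. Small cores in $3$-uniform hypergraphs. \emph{J. Combin. Theory Ser. B} 122 (2017), 897--910.

\bibitem{SuT} B. Sudakov and I. Tomon. Tur\'an number of bipartite graphs with no $K_{t,t}$. \emph{Proc. Amer. Math. Soc.} 148 (2020), 2811--2818.

\end{thebibliography}
\end{document}
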